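# Pinching of complex hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $m\ge3$, the optimal curvature pinching in the quasi-isometry class of $\mathbb CH^m$ is $-\left(\frac m{m+1}\right)^2$, and not the conjectured $-\frac14$. The bound supplied by $L^p$-cohomology is therefore sharp. The metrics come from expanding maps of Heisenberg nilmanifolds which are far closer to being conformal than the algebraic ones. It also follows that the optimal pinching of $\mathbb HH^m$ tends to $-1$ at rate $1/m$. The method does not cover the complex and octonionic planes.

## 1. Introduction

### 1.1 Optimal pinching

A metric is *$\delta$-pinched*, $-1\le\delta<0$, if after rescaling its sectional curvature lies in $[-1,\delta]$. The *optimal pinching* $\delta(X)$ is the infimum of those $\delta$ for which $X$ is quasi-isometric to a complete, simply connected, $\delta$-pinched manifold.

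Gromov [G2] asked whether the pinching $-\frac14$ of the rank one symmetric spaces of nonconstant curvature can be improved. On compact quotients of $\mathbb CH^m$ it cannot [H, YZ]. Pansu computed $\delta(X)$ for certain other homogeneous spaces [P1], and proposed an argument for $\mathbb CH^2$ based on cup-products [P2]. In [P3] he describes that approach as inconclusive and records the conjecture $\delta(X)=-\frac14$. He also proves there that $\sqrt{-\delta(X)}\le\frac{n-1}{Q-1}$, where $n$ and $Q$ are the topological and Hausdorff dimensions of the boundary.

### 1.2 Complex hyperbolic spaces

**Theorem 1.** *For $m\ge3$,*
$$\delta(\mathbb CH^m)=-\Big(\frac m{m+1}\Big)^2 .$$
*Every larger negative value is achieved by a smooth metric bi-Lipschitz to the symmetric one.*

The lower bound follows quickly from [P1]. The new part is the construction of metrics. We do not know whether the infimum is attained.

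### 1.3 Expanding maps

Let $N$ be a graded two-step nilpotent group, identified with $\mathbb R^n$ by a graded basis with integer structure constants. Let $\Delta_\lambda$ be its dilations and $\Gamma$ the lattice $2\mathbb Z^n$. Let $g$ be the left-invariant metric for which the basis is orthonormal.

**Definition.** A *model* of integer ratio $\lambda\ge2$ is a diffeomorphism $F=\Delta_\lambda\circ h$ of $N$, where $h$ is joined to the identity by an isotopy commuting with $\Gamma$. It has *exponents* $(a,b)$ if $\lambda^a|v|\le|DF(v)|\le\lambda^b|v|$ for all tangent vectors $v$.

The dilation itself has exponents $(1,2)$.

**Theorem 2.** *For $m\ge3$ and $\epsilon>0$, the Heisenberg group of dimension $2m-1$ has a model with exponents $(1-\epsilon,\,1+\frac1m+\epsilon)$.*

The number $\frac m{m+1}$ is also Gromov's bound in the Hölder equivalence problem for this group [G3]. The closest earlier construction is that of Wenger and Young [WY]. By iteration across scales, they obtain degree one maps to the three-dimensional Heisenberg group with Hölder exponent above $\frac12$. Their maps collapse open sets, whereas we need diffeomorphisms with bounds on both sides.

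### 1.4 Quaternionic hyperbolic spaces

**Theorem 3.** *For $m\ge7$ and $\ell=\lceil m/3\rceil$,*
$$-\Big(\frac{4m-2}{4m+1}\Big)^2\le\delta(\mathbb HH^m)\le-\Big(\frac{\ell}{\ell+1}\Big)^2 .$$

The left inequality is that of [P3]. The exact value remains open.

## 2. Method

### 2.1 Sharing the extra expansion

On the Heisenberg group, $\Delta_R$ expands all directions by $R$ and one direction by an extra factor $R$. We carry along a flag of foliations $\mathcal F_1\subset\mathcal F_2\subset\cdots$. Differentials are then triangular, and only diagonal terms matter in a long product.

The extra factor falls on $\mathcal F_i/\mathcal F_{i-1}$ when $\mathcal F_{i-1}$ is tangent to the contact structure and $\mathcal F_i$ is transverse to it. A corrugation argument in the style of Nash [N] arranges this by an isotopy, for any $i\le m-1$. Letting these indices take turns gives the exponent $1+\frac1{m-1}$.

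### 2.2 The Legendrian dimension

To reach $1+\frac1m$, one would like to make $\mathcal F_{m-1}$ Legendrian. We only do so outside a set which occupies a fraction $1/R$ of each leaf. On that set, reparametrizing the leaves recovers the missing factor $R$. The outcome varies from point to point, so later choices are made according to what each orbit has already received.

### 2.3 Bootstrapping

This operation damages the geometry of the flag. However, any model with $b<2a$ repairs it in time $O(\log R)$. Each such model thus yields a better one, and the exponents converge to $(1,1+\frac1m)$.

### 2.4 Plan of the article

Section 3 fixes the language. Sections 4 and 5 construct the two kinds of steps, and Section 6 repairs flags. Theorems 2, 1 and 3 are proved in Sections 7, 8 and 9 respectively.

## 3. Flags and steps

Through Section 7, $m\ge3$ and $N$ is the Heisenberg group of dimension $n=2m-1$. Let $\tau$ be its unit invariant contact form and $Z$ the central field with $\tau(Z)=1$. Put $g_R=\Delta_R^*g$ and $N_\Lambda=\Delta_\Lambda\Gamma\backslash N$. We compose maps $\Delta_\mu\circ h:N_\Lambda\to N_{\mu\Lambda}$ with $h$ isotopic to the identity. Any such composition starting from $N_1$ lifts to a model.

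### 3.1 Conventions

All objects depend on a large integer $R$ and live on some $N_\Lambda$, where $\Lambda$ may depend on $R$. The constants in $O(\cdot)$, $\gtrsim$ and $\approx$ are independent of $R$.

An object is *bounded* if each of its derivatives is $O(1)$ and the open conditions imposed on it hold uniformly. An isotopy from the identity is *polynomial* if its derivatives of order $r\ge1$, and those of the inverse maps, are $O(R^{Cr})$. Here and below, **a constant $C$ in an exponent of $R$ depends only on $m$**.

Fix an invariant orthonormal frame $e^0$ with $e^0_{m-1}=Z$ and $e^0_1,\dots,e^0_{m-2}$ commuting. Orthonormal frame fields of the same orientation are then maps to $SO(n)$. A *flag* is such a field $e$ for which every $\mathcal F_k=\operatorname{span}(e_1,\dots,e_k)$ is integrable; $e^0$ is one. A diffeomorphism $f$ carries $e$ to a flag $f_*e$, by Gram–Schmidt orthonormalization. A flag is

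- *tame* if a bounded path of frame fields joins it to $e^0$;
- *adapted* if $\tau=0$ on $\mathcal F_{m-2}$ and $\tau(e_{m-1})\gtrsim1$.

Its *blocks* are the $m-1$ *lines* $\mathcal F_i/\mathcal F_{i-1}$, $i<m$, and the two *transverse blocks* $\mathcal F_{m+1}/\mathcal F_{m-1}$ and $TN/\mathcal F_{m+1}$. The differential of $f$ maps the blocks of $e$ to those of $f_*e$.

### 3.2 Steps

Let $S=\Delta_{R^d}\circ h$, with $h$ the end of a polynomial isotopy. Given a flag, write $R^{d+\kappa_i}$ for the expansion of $DS$ on the $i$-th line, and put $\kappa_m=d-\sum_{i<m}\kappa_i$. These functions are the *charges*. Relations between charges are understood up to $o(1)$ as $R\to\infty$.

We call $S$ a *step of duration $d$* if all charges are nonnegative and the singular values of $DS$ on the transverse blocks are $\gtrsim R^d$ and $O(R^{d+\kappa_m})$.

### 3.3 Linear algebra

**Lemma 1.** *For any flag, the identity from $g_\mu$ to $g_{\mu R}$ has singular values $R,\dots,R,R^{1+s_j}$ on the $j$-th block, with $s_j\ge0$ and $\sum s_j=1$. It multiplies volume on a $k$-plane $E$ by $\approx R^k\max(1,R\,|\mu^2\tau_{|E}|_{g_\mu})$.*

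**Proof.** We have $R^{-2}g_{\mu R}=g_\mu+(R^2-1)(\mu^2\tau)^2$. A nonnegative perturbation of rank at most one induces such a perturbation on subspaces and quotients. Taking determinants gives the remaining claims. q.e.d.

**Lemma 2.** *Let $T_1,\dots,T_K$ be block triangular matrices with $p$ blocks, and let $M\ge1$. Suppose that $\|T_k\|\le M\mu$, and that the diagonal part of any product of $l$ consecutive factors has norm at most $M\mu^l$. Then $\|T_K\cdots T_1\|\le(2K+1)^pM^{2p}\mu^K$.*

**Proof.** Split each factor into its diagonal and strictly triangular parts, and expand. Terms with $p$ or more strictly triangular factors vanish. q.e.d.

## 4. Isotropic foliations

**Proposition 3.** *A tame flag can be made adapted by a bounded isotopy.*

By Gray's stability theorem, it suffices to keep the flag fixed and deform $\tau$ along a bounded path of contact forms.

Fix $1\le k\le m-2$ and put $\mathcal G=\mathcal F_{k-1}$. For a 1-form $\gamma$ vanishing on $\mathcal G$, set
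$$j\gamma=(\gamma,\ \iota_{e_1}d\gamma,\dots,\iota_{e_{k-1}}d\gamma).$$
These $k$ forms vanish on $\mathcal G$, and on $\mathcal F_k$ if $\gamma$ does. Since $\iota_{e_i}d\gamma=\mathcal L_{e_i}\gamma$, they involve only derivatives of $\gamma$ along $\mathcal G$. Call $\gamma$ *regular* if they are independent. A contact form vanishing on $\mathcal G$ is regular.

### 4.1 Regular forms

**Lemma 4.** *Let $E$ be the annihilator of $\mathcal G$ or of $\mathcal F_k$.*

1. *A bounded field of $k$-frames in $E$ is boundedly homotopic to some $j\gamma$, with $\gamma$ a section of $E$ as $C^0$-close as we wish to the first vector.*
2. *A bounded path of $k$-frames in $E$ from $j\gamma_0$ to $j\gamma_1$ is boundedly homotopic, with fixed ends, to a path $j\gamma_t$.*

**Proof.** Regularity is an open relation. In a principal subspace of $J^1E$, its complement is empty, everything, or an affine subspace of codimension at least $n-2k+1\ge4$. The relation is therefore ample. By Gromov's convex integration theorem, open ample relations satisfy the relative, parametric and $C^0$-dense $h$-principle [G1; EM, Chapter 18].

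To obtain bounds, cover $N_1$, or $N_1\times[0,1]$, by finitely many small cubes. Treat them in turn, handling all lifts of one cube simultaneously. On each lift, the relative theorem gives a local perturbation which makes the formal solution holonomic there, and leaves it unchanged on a smaller neighbourhood of the set already treated. The local data range over a compact subset of $C^\infty$. By openness, a perturbation chosen for one datum works for nearby data, after a small linear correction restoring holonomy. Finitely many perturbations therefore suffice. q.e.d.

### 4.2 Corrugation

**Lemma 5.** *Let $\gamma_t$ be a bounded path of regular forms vanishing on $\mathcal G$, with $\gamma_0$ a bounded contact form. There is a bounded path of contact forms $\alpha_t$ vanishing on $\mathcal G$, such that $\alpha_0=\gamma_0$, $j\alpha_t$ is as $C^0$-close as we wish to $j\gamma_t$, and $\alpha_1=\gamma_1$ on $\mathcal F_k$.*

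**Proof.** *The elementary move.* Let $\alpha$ be a bounded contact form vanishing on $\mathcal G$. On a ball, let $f$ and $\theta$ be bounded functions, with $f$ compactly supported. Assume that $d\theta=0$ on $\mathcal G$ and that, uniformly,
$$d\theta(e_k)\ne0,\qquad d\theta\notin\operatorname{span}j\alpha.\tag{1}$$
We deform $\alpha$ through contact forms so as to add $f\,d\theta$, up to a small error.

The common kernel $\mathcal D$ of $d\theta$ and $j\alpha$ is a subbundle of $\ker\alpha$ of rank $2m-2-k\ge m$. Hence $d\alpha$ vanishes nowhere on $\mathcal D$. Choose finitely many bounded sections $U_l,W_l$ of $\mathcal D$, $l=1,2,\dots$, with $\sum l\,d\alpha(U_l,W_l)=2$. Let $\chi$ be a cutoff equal to 1 on $\operatorname{supp}f$, and put
$$V_s=\sum_l\big(f\cos(ls)\,U_l+\chi\sin(ls)\,W_l\big).$$
The mean of $\frac12d\alpha(V_s,\partial_sV_s)$ over $s$ is $f$. This function therefore equals $f+\partial_sG_s$, with $G_s$ periodic of mean zero.

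Choose $Y\in\ker d\theta$ with $\alpha(Y)=1$. Let $\phi_s^r$ be the flow at time $r$ of $\varepsilon V_s-\varepsilon^2G_sY$, and let $\phi_s=\phi_s^1$. Since $\alpha(V_s)=0$,
$$\phi_s^*\alpha=\alpha+\varepsilon\,\iota_{V_s}d\alpha+O(\varepsilon^2),$$
$$\alpha(\partial_s\phi_s)=\int_0^1\big(\partial_s(\alpha(\partial_r\phi^r_s))+d\alpha(\partial_r\phi^r_s,\partial_s\phi^r_s)\big)\,dr=\varepsilon^2f+O(\varepsilon^3).$$

Set $h(x)=\phi_s(x)$ with $s=\theta(x)/\varepsilon^2$. This map preserves each level of $\theta$. It is thus a diffeomorphism, with Jacobian $1+O(\varepsilon)$, and
$$h^*\alpha=\alpha+f\,d\theta+\varepsilon\mu+\varepsilon^2\nu .$$
The coefficients of $\mu$ and $\nu$ are bounded smooth functions of $(x,s,\varepsilon)$, and $\mu$ vanishes on $\mathcal G$.

Let $X\in\ker\alpha$ satisfy $\iota_Xd\alpha=d\theta$ on $\ker\alpha$. It spans the kernel of $\alpha\wedge d\theta\wedge d\alpha^{m-2}$, and $X\notin\mathcal G$ by (1). Choose $\nu'$, linear in $\nu$, with $\nu'=\nu$ on $\mathcal G$ and $\nu'(X)=0$. Put
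$$\alpha'=h^*\alpha-\rho,\qquad\rho=\varepsilon^2\nu'+\varepsilon c\,d\theta,\qquad c=\frac{(\mu+\varepsilon\nu-\varepsilon\nu')(e_k)}{d\theta(e_k)}.$$
Then $\alpha'=\alpha+f\,d\theta$ on $\mathcal F_k$. Since $s$ is constant along $\mathcal G$, also $j\alpha'=j(\alpha+f\,d\theta)+O(\varepsilon)$.

To see that $\alpha'$ is contact, note that
$$d(h^*\alpha)=d\alpha+O(\varepsilon)+d\theta\wedge O(\varepsilon^{-1}),\qquad d\rho=O(\varepsilon^2)+d\theta\wedge(\partial_s\nu'+O(\varepsilon)).$$
A nonzero exterior product contains $d\theta$ at most once. Hence $\alpha'\wedge(d\alpha')^{m-1}$ differs from $h^*(\alpha\wedge d\alpha^{m-1})$ by $O(\varepsilon)$ plus a multiple of $\alpha\wedge d\theta\wedge\partial_s\nu'\wedge d\alpha^{m-2}$. The last form is zero, because $\partial_s\nu'(X)=0$. So $\alpha'$ is contact for small $\varepsilon$. Replacing $(V,G,f)$ by $(tV,t^2G,t^2f)$ gives the path from $\alpha$ to $\alpha'$.

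*Following $\gamma_t$.* The annihilator of $\mathcal G$ has rank $n-k+1>k$. So for each $t$, on each ball of a fixed small radius, it has a basis of differentials $d\theta$ satisfying (1) uniformly for $\gamma_t$.

Fix a bounded partition of unity on such balls, then subdivide $[0,1]$ finely. Each increment of $\gamma_t$ becomes a sum of $C^1$-small terms $f\,d\theta$. These fall into a bounded number of groups with disjoint supports. Add the groups successively by the elementary move, taking each $\varepsilon$ small in terms of the preceding bounds. The current $j\alpha$ stays close to $j\gamma_t$, so (1) persists. The number of moves is independent of $R$. q.e.d.

### 4.3 Proof of Proposition 3

Let $\mathcal A_k$ consist of the pairs $(\alpha,\omega)$ of a 1-form and a 2-form, both restricting to zero on $\mathcal F_k$, with $\alpha\wedge\omega^{m-1}\ne0$. Let $(\alpha_*,\omega_*)\in\mathcal A_{m-2}$ have in the frame $e$ the coefficients that $(\tau,d\tau)$ has in $e^0$. In particular $\alpha_*(e_{m-1})=1$.

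By induction on $k$, we deform $\tau$ to a contact form $\alpha$ such that a bounded path in $\mathcal A_k$ joins $(\alpha,d\alpha)$ to $(\alpha_*,\omega_*)$. For $k=0$ this follows from tameness.

Assume the claim for $k-1$. Consider the map
$$\pi(\alpha,\omega)=(\alpha,\iota_{e_1}\omega,\dots,\iota_{e_{k-1}}\omega)$$
from $\mathcal A_{k-1}$ to the $k$-frames annihilating $\mathcal G$. Automorphisms of the tangent space fixing $\mathcal G$ pointwise act transitively on these frames, and $\pi$ is equivariant. So bounded homotopies lift through $\pi$. Moreover, $\mathcal A_k$ is exactly the preimage of the frames annihilating $\mathcal F_k$.

Lemma 4(1) deforms $\pi(\alpha_*,\omega_*)$, through frames annihilating $\mathcal F_k$, to some $j\gamma_1$ with $\gamma_1$ close to $\alpha_*$. Lemma 4(2) replaces the path $j\alpha\to\pi(\alpha_*,\omega_*)\to j\gamma_1$ by a path $j\gamma_t$. Lemma 5 then gives contact forms $\alpha_t$, with $\alpha_1$ vanishing on $\mathcal F_k$ and close to $\alpha_*$.

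Consider the path $(\alpha_1,d\alpha_1)\to(\alpha,d\alpha)\to(\alpha_*,\omega_*)$ in $\mathcal A_{k-1}$. By construction, its projection is boundedly homotopic, with fixed ends, to a path of frames annihilating $\mathcal F_k$. Lifting this homotopy completes the induction. At $k=m-2\ge1$, the form obtained vanishes on $\mathcal F_{m-2}$ and is at least $\frac12$ on $e_{m-1}$. q.e.d.

### 4.4 Subcritical steps

**Proposition 6.** *Let $e$ be tame and adapted, and let $\rho_1,\dots,\rho_{m-2}$ be bounded functions with values in $[0,1]$. There is a step of duration 1 such that*

- *$\kappa_m=0$;*
- *$\kappa_i=0$ where $\rho_i=0$, for $i\le m-2$;*
- *$\kappa_{m-1}=0$ where some $\rho_i$ equals 1.*

*If all $\rho_i\equiv0$, or if $\rho_1\equiv1$, the image flag is tame.*

**Proof.** Let $e_i^*$ be the dual coframe. For a small constant $\varepsilon$, Gray's theorem gives a bounded isotopy with $h^*\tau$ a positive multiple of $\tau+\varepsilon\sum\rho_ie_i^*$. Take $S=\Delta_R\circ h$. By Lemma 1, it multiplies volume on $\mathcal F_k$ by $\approx R^k\max(1,R\rho_1,\dots,R\rho_k)$ for $k\le m-2$, and by $\approx R^m$ for $k=m-1$. This gives the charges.

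In the two special cases, the flag $h_*e$ has an index $l$ with $\tau=0$ on $\mathcal F_{l-1}$ and $\tau(e_l)\gtrsim1$. Subtract multiples of $e_l$ from the later vectors, so that all vectors but $e_l$ lie in $\ker\tau$. Write $e_l=e'+\tau(e_l)Z$. Up to positive factors, the dilation replaces $e_l$ by $se'+\tau(e_l)Z$ with $s=1/R$. For $s\in[0,1]$ these frames form a bounded path, and composing with $\Delta_R^{-1}$ only reduces derivatives. q.e.d.

**Corollary 7.** *There are models with exponents arbitrarily close to $(1,\frac32)$.*

**Proof.** Start from $e^0$ on $N_1$. Alternate the two special steps $K$ times, adapting the flag before each. A pair of steps has ratio $R^2$. It expands the distinct lines $1$ and $m-1$ by $\approx R^3$, and the other blocks by $\approx R^2$. Apply Lemma 2 to the differential and its inverse, taking first $K$ and then $R$ large. q.e.d.

## 5. The critical step

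**Proposition 8.** *Let $e$ be bounded and adapted, and let $A$ be a function with Lipschitz constant $O(1)$. There is a step of duration 2 with $\kappa_m\ge1$ where $A\le-1$, and $\kappa_m\le1$ where $A\ge1$.*

The step will be $\Delta_{R^2}\circ\Phi\circ\Psi^{-1}$. The map $\Phi$ makes most of $\mathcal F_{m-1}$ Legendrian, and $\Psi$ compensates on the rest.

### 5.1 Cells and tubes

Use bounded charts in which $\mathcal F_k=\ker(dx_{k+1},\dots,dx_n)$ and $dx_k(e_k)>0$. For a small constant $r$, cover $N_\Lambda$ by an ordered family of boxes
$$B_c=\{|x_1|<r,\ |x_1+x_i|<r\text{ for }i\ge2\},$$
whose doubles have bounded multiplicity. The *cells* are the sets $B_c\setminus\bigcup_{c'<c}\overline{B_{c'}}$. A cell is *active* if $A$ takes a negative value on it.

In each chart, write $(u_1,\dots,u_m)=(x_m,\dots,x_n)$. The *tubes* of the corresponding cell are its subsets
$$\{|x_1+Ru_j-k_j|<1\text{ for all }j\},\qquad\mathbf k\in(2\mathbb Z)^m .$$
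The *wall functions* of the chart are $x_1/r$, $(x_1+x_i)/r$ and $x_1+Ru_j$. Let $\mathcal E$ be the set of points of some $\frac32B_c$ at which one of its wall functions is within $C_1/R$ of an odd integer. The constant $C_1$ is chosen below.

### 5.2 Helices

**Lemma 9.** *Give $\mathbb C\times\mathbb R$ the contact form $d\zeta-\frac12\operatorname{Im}(\bar w\,dw)$. For $\varrho>0$ there is an isotopy $h_t$, periodic in $\zeta$ and supported in $|w|\le2\varrho$, such that $h_1$ maps all vertical lines near the axis to Legendrian curves.*

**Proof.** With $s=2\zeta/\varrho^2$, consider
$$(w,\zeta)\mapsto\big(w+t\varrho e^{is},\ \zeta+\tfrac t2\operatorname{Im}(\bar w\varrho e^{is})\big).$$
This map embeds the axis and has Jacobian $1+t^2$ along it, so it embeds a neighbourhood. For $t=1$, differentiating in $s$ shows that vertical lines become Legendrian. Now extend the isotopy in $\mathbb C\times(\mathbb R/\pi\varrho^2\mathbb Z)$. q.e.d.

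### 5.3 The map $\Phi$

**Lemma 10.** *For $C_1$ large, there is a polynomial isotopy supported in the active cells whose end $\Phi$ has the following properties, with respect to $g_R$.*

1. *The restriction of $D\Phi$ to $\mathcal F_{m-1}$ is uniformly bi-Lipschitz.*
2. *The singular values on the transverse blocks are $\gtrsim1$. They are $O(R)$ on $\mathcal E$ and $O(1)$ elsewhere.*
3. *In active cells, outside $\mathcal E$, we have $D\Phi(\mathcal F_{m-1})\subset\ker\tau$.*

**Proof.** We work separately in each tube of an active cell.

*Coordinates.* The axis $\{Ru=\mathbf k\}$ is a plaque of $\mathcal F_{m-1}$, on which $\tau$ is a positive multiple of $dx_{m-1}$. The relative Darboux theorem [AG] says that a germ of contact form along a submanifold is determined, up to diffeomorphism, by its restriction when that restriction is nonzero. It gives coordinates $(q,z,w,p)\in\mathbb R^{m-2}\times\mathbb R\times\mathbb C\times\mathbb R^{m-2}$ with
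$$\ker\tau=\ker\big(dz-p\cdot dq-\tfrac12\operatorname{Im}(\bar w\,dw)\big),$$
such that the axis is $\{w=p=0\}$ and $q_i=x_i$ on it. Moser's proof makes these coordinates bounded on a ball of fixed size. This ball contains $2B_c$ if $r$ is small.

Multiply $q,w,p$ by $R$ and $z$ by $R^2$, keeping their names. Put
$$y=(q,z),\qquad W=(w,p)\in\mathbb R^m,\qquad U=Ru-\mathbf k,\qquad\varphi=q_1/R .$$
On the tube, $g_R$ is uniformly equivalent to the Euclidean metric in $(y,W)$. Also $U=M(y)W+O(1/R)$, with all derivatives, where $M^{\pm1}$ is bounded. So $(y,U)$ are equally good coordinates. In them, $\mathcal F_{m-1}$ is given by $U=\text{const}$, and $\mathcal F_{m+1}$ by $(U_3,\dots,U_m)=\text{const}$. Finally $\varphi=x_1+O(1/R)$ and $|\varphi|\le\frac14$.

*Cutoffs.* For $i=1,2,3$, let
$$\chi_i=\beta_i(y)\prod_{j=1}^m\sigma_i(U_j+\varphi).$$
Here $\sigma_i$ is even, and decreases from 1 to 0 in an interval of length $\approx1/R$ lying at distance $\approx1/R$ below 1. The function $\beta_i$ is the restriction to the axis of a cutoff for the cell, whose transition takes place at $g$-distance $\approx1/R$ from the boundary.

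Choose them so that $\chi_1$ is supported in the tube, and $\beta_i,\sigma_i$ equal 1 near the supports of $\beta_{i+1},\sigma_{i+1}$. Then
$$\partial_y\chi_i=O(1),\qquad\partial_U\chi_i=O(R),\qquad\partial_z\beta_i=O(1/R).$$
For $C_1$ large, $\chi_3=1$ near every point of the tube outside $\mathcal E$.

*Contractions.* Let $c_1,c_2$ be small constants. Keeping $y$ fixed, let $P_1$ multiply $U$ by $1-(1-c_1)\chi_1$, and let $P_2$ multiply $(U_1,U_2)$ by $1-(1-c_2)\chi_2$.

In the variables it moves, each map has differential $\theta I+U\otimes d\theta$, where $\theta$ is the multiplier. Wherever $\sigma_i'(U_j+\varphi)\ne0$, the number $U_j$ has the opposite sign and $|U_j|\ge\frac12$. Hence $d\theta(U)\gtrsim|d\theta|$ in those variables. The differential therefore has norm $O(R)$ and inverse $O(1)$. The derivatives in $y$ are $O(1)$.

The map $P_2$ preserves $U_3,\dots,U_m$, and $P_1$ is linear near the support of $P_2$. So $P_1P_2$ has properties 1 and 2.

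*Straightening.* Choose the sign so that $W=(\pm U_1,U_2,\dots,U_m)$ has the same orientation behaviour as $M$. The variable $y$ ranges over a ball. There is thus a bounded isotopy fixing $y$, supported in $|U|_\infty\le\frac12$, whose end sends each $U$ with $|U|_\infty\le2c_1$ to the point with these $W$-coordinates. This requirement fixes $c_1$. Let $Q$ be that isotopy at time $\beta_1(y)$.

On $QP_1\{\chi_1=1\}$, the image of $\mathcal F_{m+1}$ under $QP_1P_2$ is exactly $\{p=\text{const}\}$.

*Twisting.* Put $\zeta=z-p\cdot q$. On a leaf $\{p=\text{const}\}$, the coordinates $(q,w,\zeta)$ are uniformly bi-Lipschitz, and the contact form restricts to that of Lemma 9. Take $\varrho=c_1/4$ and set
$$H(q,p,w,\zeta)=(q,p,h_t(w,\zeta)),\qquad t=\beta_3(y)\prod_{j\ge3}\sigma_3(W_j/c_1+\varphi).$$
Along these leaves, $\partial_wt=0$, $\partial_\zeta t=O(1/R)$ and $\partial_qt=O(1)$. So $H$ is a diffeomorphism, uniformly bi-Lipschitz on each leaf. It preserves $p$, and its support lies in $QP_1\{\chi_1=1\}$. It therefore changes all blocks by bounded factors. Its large derivative in $p$ is off the diagonal.

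Set $\Phi=HQP_1P_2$. Where $\chi_3=1$, the map $QP_1P_2$ sends $\mathcal F_{m-1}$ to $\{W=\text{const}\}$, with $|w|\le2c_1c_2$. If $c_2$ is small, $H$ turns these leaves into products of the $q$-space with Legendrian curves. This is property 3. Multiplying the cutoffs by a parameter in $[0,1]$ gives the polynomial isotopy. q.e.d.

### 5.4 The map $\Psi$

**Lemma 11.** *There are a function $J$, with $\frac12\le J=O(R)$ and $J\approx R$ on $\mathcal E$, and a $C^0$-small polynomial isotopy along the leaves of $\mathcal F_{m-1}$, whose end $\Psi$ has the following property. From $g$ at $\Psi(x)$ to $g_R$ at $x$, the differential of $\Psi^{-1}$ expands line $m-1$ by $\approx R^2/J(x)$, and all other blocks by $\approx R$.*

**Proof.** Let $v=e_1+e_{m-1}/R$, with flow $\phi_s$. Choose a 2-periodic function $T$ with $|T|\le1$, $T'\ge-1$, $T^{(i)}=O(R^i)$, and $T'\approx R$ within $C_1/R$ of the odd integers. Let $\rho_c$ be a bounded cutoff, equal to 1 on $\frac32B_c$ and supported in $2B_c$. Summing over charts and their wall functions $\nu$, put
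$$t=\varepsilon\sum_{c,\nu}\rho_c\,T(\nu),\qquad J=1+dt(v),\qquad\Psi(x)=\phi_{t(x)}(x).$$

Each $d\nu$ is $O(1)$ on $\mathcal F_{m-1}$ and satisfies $d\nu(v)\gtrsim1$. For a small constant $\varepsilon$, the stated bounds on $J$ follow, together with $|dt_{|\mathcal F_{m-1}}|=O(J)$. Thus $\Psi$ is a diffeomorphism, and scaling $t$ gives the isotopy. We have
$$D\Psi^{-1}=(I-v\otimes dt/J)\circ(D\phi_t)^{-1}.$$

On $TN/\mathcal F_{m-1}$ this map is bounded with bounded inverse, and there $g_R\approx R^2g$. On $\mathcal F_{m-1}$ it multiplies volume, from $g$ to $g_R$, by $\approx R^m/J$. It remains to show that every vector of $\mathcal F_{m-2}$ is expanded by $\approx R$.

The flow of $e_1$ preserves $\mathcal F_{m-2}$. So the plane $E=(D\phi_t)^{-1}\mathcal F_{m-2}\subset\mathcal F_{m-1}$ makes a $g$-angle $O(\varepsilon/R)$ with $\mathcal F_{m-2}$. For $R^{-2}g_R$, the vectors $e_1,\dots,e_{m-2},e_{m-1}/R$ are orthogonal, with lengths $\approx1$. Hence this metric is equivalent to $g$ on $E$, and in it $E$ is uniformly transverse to $v$. The map $I-v\otimes dt/J$ is bounded on $E$ and is the identity modulo $v$. It is therefore uniformly bi-Lipschitz on $E$. q.e.d.

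### 5.5 Proof of Proposition 8

View $S=\Delta_{R^2}\Phi\Psi^{-1}$ as $\Psi^{-1}$ from $g$ to $g_R$, followed by $\Phi$, followed by the identity from $g_R$ to $g_{R^2}$. At the point $\Psi(x)$, let $\gamma=\log_RJ(x)$. Let $s_j$ be the numbers of Lemma 1 for the last factor, and put $s=\sum_{i<m}s_i$. Lemmas 10 and 11 give
$$\kappa_i=s_i\quad(i\le m-2),\qquad\kappa_{m-1}=s_{m-1}+1-\gamma,\qquad\kappa_m=1+\gamma-s .$$
All charges are nonnegative. The transverse singular values of $\Phi$ are $O(J)$. So those of $S$ are $\gtrsim R^2$ and $O(R^{2+\gamma+1-s})$, and $S$ is a step.

On $\mathcal E$ we have $\gamma=1$, and on the rest of the active cells we have $s=0$. In both cases $\kappa_m\ge1$. Outside the active cells $\Phi$ is the identity, so $s=1$ and $\kappa_m=\gamma\le1$. Finally, when $r$ and $\varepsilon$ are small, $A(\Psi(x))\le-1$ puts $x$ in an active cell or in $\mathcal E$, while $A(\Psi(x))\ge1$ puts it outside the active cells. q.e.d.

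## 6. Flattening

### 6.1 Short homotopies

Call a frame field *$(M,L)$-trivial* if it is joined to $e^0$ by a homotopy which is $M$-Lipschitz in space and $L$-Lipschitz in time.

**Lemma 12.** *There are $L_0$ and $C$, depending only on $m$, such that an $(M,L)$-trivial field with $M\ge1$ and $L\ge2$ is $(L^CM,L_0)$-trivial.*

**Proof.** We use a theorem of Calder and Siegel [CS]. Homotopic maps from a finite $n$-complex to a closed manifold with finite fundamental group are joined by a homotopy whose tracks have length at most some $B$, depending only on $n$ and the target. Take the target $SO(n)$ and an integer $L_0>B+3$.

Let $\mathcal P$ be the compact space of sequences $(\gamma_0,\dots,\gamma_{4L_0})$ in $SO(n)$ with consecutive distances at most $\frac12$. Its two endpoint maps are homotopic. On the $n$-skeleton of a fine triangulation of $\mathcal P$, fix a Lipschitz homotopy between them of speed at most $L_0-2$.

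An $M$-Lipschitz family of $2L_0$-Lipschitz paths defines a map $N_\Lambda\to\mathcal P$. Simplicial approximation moves it slightly to a $C'M$-Lipschitz map into that skeleton, with $C'=C'(m)$. We obtain a family of $L_0$-Lipschitz paths with the same endpoints.

Applied to successive pieces of a homotopy with $L=2^iL_0$, this halves $L$ and multiplies $M$ by a fixed constant. Repeat $O(\log L)$ times. q.e.d.

### 6.2 Iterating a model

The first estimate below is the one behind nonstationary linearization; compare [GK].

**Proposition 13.** *There is $D=D(m)$ with the following property. Let $F$ be a fixed model of ratio $\lambda$ and exponents $(a,b)$, with $\eta=2a-b\ge\frac14$. If $e$ is tame, $S$ is one of the above steps and $\lambda^j\ge R^D$, then $(F^jS)_*e$ is tame.*

**Proof.** *Derivatives.* Write differentials as matrices in $e^0$. On a unit ball centred at $x_0$, put $G_j=F^{-j}$, $L_j=DG_j(x_0)$ and $M_j=L_j^{-1}DG_j$. Then
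$$M_{j+1}(x)=L_j^{-1}\big[DG_1(G_jx_0)^{-1}DG_1(G_jx)\big]L_j\;M_j(x).$$
The bracket is $I+O(\lambda^{-aj})$ in $C^0$. The same holds in $C^r$ once the $M_j$ are known to be bounded in $C^{r-1}$. Conjugation by $L_j$ multiplies norms by at most $\lambda^{(b-a)j}$. Since $\sum\lambda^{-\eta j}<\infty$, induction on $r$ shows that the $M_j^{\pm1}$ are bounded in every $C^r$.

For any frame field $e'$, the value $F^j_*e'(x)$ is the orthonormalization of
$$M_j(x)^{-1}\cdot\big[L_j^{-1}e'(G_jx)\,e'(G_jx_0)^{-1}L_j\big]\cdot F^j_*e'(x_0).$$
Differentiating at $x_0$ gives
$$\operatorname{Lip}(F^j_*e')\le C_F\,(1+\lambda^{-\eta j}\operatorname{Lip}e').\tag{2}$$
For $e'=S_*e$, the derivatives of order $r$ are $O(R^{Cr})$. If $D\ge4C$, the chain rule shows that the bracket is $I+O(R^C\lambda^{-\eta j})$ in every $C^r$. So $(F^jS)_*e$ is bounded.

*The homotopy.* The isotopy defining $S$, followed by a path of diagonal matrices, shows that $S_*e$ is $(O(R^C),O(R^C))$-trivial. By Lemma 12 it is $(O(R^{C'}),L_0)$-trivial.

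Let $e'$ be $(M,L_0)$-trivial. A fixed null-homotopy of $DF:N_1\to GL_n^+$ joins $F_*^{i+1}e'$ to $(F^i_*e')\circ F^{-1}$ at bounded speed. Compose it with $F^{-(l-i-1)}$ and concatenate for $0\le i<l$. By (2) and $a\ge\eta$, the field $F^l_*e'$ is
$$\big(C_F(1+\lambda^{-\eta l}M),\ C_F\,l\big)\text{-trivial}.$$
For a fixed large $l$, Lemma 12 makes it $(C_F'+\lambda^{-\eta l/2}M,L_0)$-trivial.

Iterating, $(F^jS)_*e$ is $(O(1),O(1))$-trivial as soon as $D\ge8C'$. Smoothing this homotopy gives a bounded path. q.e.d.

## 7. Proof of Theorem 2

Let $F$ be a model as in Proposition 13. One exists by Corollary 7. We construct a better one.

### 7.1 Cycles

Start from $e^0$ on $N_1$ and perform $K$ *cycles*. A cycle consists of one critical step followed by $m-2$ subcritical steps, so its duration is $m$. Before each step, adapt the flag by Proposition 3. After each step, apply the least power of $F$ with ratio at least $R^D$, which makes the flag tame again. Implicit constants may depend on $F$ and $K$, but $D$ does not.

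Let $A_i$ be the sum of the charges $\kappa_i$ received so far along an orbit, viewed as a function on the current manifold. A step turns Lipschitz constants $O(1)$ into $O(R^C)$. After increasing $D(m)$, the $A_i$ therefore have Lipschitz constants $O(1)$ before each step. Let $\bar A$ be the mean of $A_1,\dots,A_{m-1}$. The steps are chosen as follows.

- In cycle $k+1$, the critical step uses $A=A_m-k$.
- Each subcritical step uses $\rho_i=1$ where $A_i\le\bar A$, and $\rho_i=0$ where $A_i\ge\bar A+1$.

**Lemma 14.** *After $k$ cycles, $|A_i-k|\le7m$ for all $i\le m$.*

**Proof.** In one cycle, $A_m-k$ changes by at most 1. It does not decrease when it is at most $-1$, and does not increase when it is at least 1. Hence $|A_m-k|\le2$. It follows that $\bar A\le k+1$ throughout the first $k$ cycles. It also follows that $l$ consecutive critical steps add at most $l+4$ to $\sum_{i<m}A_i$.

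A subcritical step charges an index $i<m$ only if $A_i\le\bar A+1$. For $i\le m-2$ this is the choice of $\rho_i$. Index $m-1$ is charged only where all $\rho_i<1$. There all the other $A_i$, $i<m$, exceed $\bar A$, so $A_{m-1}<\bar A$.

If the last subcritical charge to $i$ occurred in cycle $k'$, then $A_i\le k'+3$ just after it. Hence $A_i\le k+7$ after $k$ cycles. The same bound holds if there was no such charge. Since $\sum_{i\le m}A_i=mk$, the lower bounds follow. q.e.d.

### 7.2 The new exponents

Put $D'=(m-1)D$. One cycle has ratio $R^{m+D'+o(1)}$, and its differential and the inverse are $O(R^C)$. By Lemma 14 and the definition of a step, the singular values of $l$ consecutive cycles on any block lie between
$$R^{\,l(m+aD')-1}\qquad\text{and}\qquad R^{\,l(m+1+bD')+14m+1}.$$
Apply Lemma 2 to the differential of the whole composition and to its inverse. We obtain a model whose exponents are within $C(m)/K+o(1)$ of
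$$\frac{D'}{m+D'}\,(a,b)+\frac m{m+D'}\,\Big(1,\ 1+\frac1m\Big).$$
Take $K$ large, then $R$ large. The new pair again satisfies $2a-b\ge\frac14$. Since $D'$ depends only on $m$, repeating the construction gives exponents converging to $(1,1+\frac1m)$. q.e.d.

## 8. Curvature

### 8.1 From a model to a metric

**Proposition 15.** *Let $X=\mathbb R\ltimes N$ be a rank one symmetric space of nonconstant curvature. Suppose that $N$ has a model with exponents $(a,b)$, $a>0$. For every $\epsilon>0$, $X$ carries a smooth bi-Lipschitz equivalent metric with curvature in $[-b^2-\epsilon,-a^2+\epsilon]$.*

**Proof.** Let $F=\Delta_\lambda h$ be the model and $T=\log\lambda$. The metrics $\gamma_k^0=(F^k)^*g$, $k\in\mathbb Z$, satisfy
$$\gamma_{k+1}=F^*\gamma_k,\qquad e^{2aT}\gamma_k\le\gamma_{k+1}\le e^{2bT}\gamma_k.\tag{3}$$

*Straightening the sequence.* At each point, inner products form a symmetric space of nonpositive curvature. Let $\gamma_k^{j+1}$ be the midpoint of $\gamma_k^j$ and $\gamma^j_{k+1}$. This is their matrix geometric mean, which is monotone and homogeneous, so (3) persists.

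Put $l^j_k=d(\gamma^j_k,\gamma^j_{k+1})$ and $\theta^j_k=d(\gamma^j_{k+1},\gamma^{j+2}_k)$. The median inequality and convexity of the distance give
$$(l_k^{j+1})^2+4(\theta^j_k)^2\le\tfrac12\big((l^j_k)^2+(l^j_{k+1})^2\big),\qquad\theta^{j+1}_k\le\tfrac12(\theta^j_k+\theta^j_{k+1}).$$
So $\sup_k\big((l^j_k)^2+4j(\theta_k^{j-1})^2\big)$ does not increase with $j$, and $\theta^j_k\to0$ uniformly. For large $j$, the broken geodesic with $\gamma(kT)=\gamma_k^j$ therefore has velocity jumps at most $\sigma^2$, with $\sigma$ as small as we wish.

This path satisfies $2a\gamma\le\dot\gamma\le2b\gamma$, and $\ddot\gamma=\dot\gamma\gamma^{-1}\dot\gamma$ between its corners. Mollify it in $t$ at scale $\sigma$. The linear inequalities persist, and the equation now holds up to $O(\sigma)$. Thus $\mathcal S=\frac12\gamma^{-1}\dot\gamma$ has spectrum in $[a,b]$, and $\dot{\mathcal S}=O(\sigma)$.

*Curvature.* Give $\mathbb R\times N$ the metric $dt^2+L^2\gamma(t)$. The map $(t,x)\mapsto(t-T,Fx)$ is an isometry. On $[0,T]\times N$ the metric is invariant under a finite index subgroup of $\Gamma$. All estimates are therefore uniform.

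For orthonormal $u,v$ tangent to $N$, the Riccati and Gauss equations give
$$K(\partial_t,v)=-\langle(\mathcal S^2+\dot{\mathcal S})v,v\rangle,$$
$$K(u,v)=-\langle\mathcal Su,u\rangle\langle\mathcal Sv,v\rangle+\langle\mathcal Su,v\rangle^2+O(L^{-2}).$$
By the Codazzi equation, the mixed terms are $O(L^{-1})$. Every plane is spanned by some $\cos\phi\,\partial_t+\sin\phi\,u$ and $v$. Its curvature thus lies in $[-b^2,-a^2]$ up to $O(\sigma)+O(L^{-1})$. Take $\sigma$ small, then $L$ large.

*Comparison with $X$.* The space $X$ is bi-Lipschitz to $dt^2+\Delta_{e^t}^*g$, which has the isometry $(t,x)\mapsto(t-T,\Delta_\lambda x)$. Let $h_s$ be the isotopy from the identity to $h$, stationary near its ends. The map $(t,x)\mapsto(t,h_{t/T}x)$ on $[0,T]\times N$ extends to a diffeomorphism conjugating the two isometries. It is bi-Lipschitz on that slab by compactness, hence everywhere. q.e.d.

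### 8.2 Proof of Theorem 1

Theorem 2 and Proposition 15 provide the metrics.

Conversely, let $M$ be complete, simply connected, $\delta$-pinched and quasi-isometric to $\mathbb CH^m$. The boundaries are homeomorphic, so $\dim M=2m$. By [P1, Théorème A], the $L^p$-cohomology $H^{k,p}(M)$ vanishes for
$$1<p\le1+\frac{\dim M-k-1}{k}\sqrt{-\delta}.$$
This cohomology is a quasi-isometry invariant of such manifolds [G2, P4].

In the ball model of $\mathbb CH^m$, let $\omega=dz_1\wedge\dots\wedge dz_m$. The volume density is proportional to $(1-|z|^2)^{-m-1}$, and $|\omega|$ to $(1-|z|^2)^{(m+1)/2}$. So $\omega\in L^p$ for all $p>\frac{2m}{m+1}$. If moreover $p\le2$, the closed form $\bar\omega$ lies in the dual space $L^{p'}$, and $\int\omega\wedge\bar\omega\ne0$. By Stokes' formula on a complete manifold, $\omega$ has no $L^p$ primitive.

Thus $H^{m,p}(M)\ne0$ for $\frac{2m}{m+1}<p\le2$. This forces $1+\frac{m-1}m\sqrt{-\delta}\le\frac{2m}{m+1}$, that is, $\sqrt{-\delta}\le\frac m{m+1}$. q.e.d.

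## 9. The quaternionic case

### 9.1 Extending a model

**Lemma 16.** *Let $N$ be as in §1.3, and let $G\subset N$ be spanned by part of the basis, including the second layer. If $G$ has a model with exponents $(a,b)$, $a\le1\le b$, then $N$ has models with exponents arbitrarily close to $(a,b)$.*

**Proof.** Let $f=\Delta_\lambda h_1$ be the model, with isotopy $h_t$. Let $V=\mathbb R^d$ be spanned by the remaining basis vectors. Each $N_\Lambda$ fibres over the torus $V/2\Lambda\mathbb Z^d$. For $k\ge1$ we construct a fibred map $N_{\lambda^k}\to N_{\lambda^{2k}}$.

List representatives $\sigma_1,\sigma_2,\dots$ of $\lambda^{-k}\mathbb Z^d/2\lambda^k\mathbb Z^d$. Take a partition of unity $\rho_l$ subordinate to the open cubes of radius $\lambda^{-k}$ about them.

For $0\le i\le k$, a point of $N_{\lambda^{k+i}}$ above the $l$-th cube dilated by $\lambda^i$ can be written $(\lambda^i\sigma_l)\,x\,v$, with $x\in G$, $v\in V$ and $|v|_\infty\le1$. The coordinate $x$ is uniformly bi-Lipschitz on fibres. It is defined modulo a subgroup of $\Gamma\cap G$, since $[\sigma_l,\Delta_{\lambda^k}\Gamma]\subset2\mathbb Z^n$. So $h_t$ acts on it.

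Let $\psi$ increase smoothly from 0 to 1 on $[0,1]$ and be constant on either side. Put $s_l=k(\rho_1+\dots+\rho_l)$, evaluated at the initial base point. For $i=0,\dots,k-1$, apply in turn, for each $l$, the map $h_t$ in the $l$-th coordinate, with
$$t=\psi(s_l-i)-\psi(s_{l-1}-i),$$
and then apply $\Delta_\lambda$.

At most $2^d$ of the $\rho_l$ are nonzero at any point. On each fibre, the composition therefore consists of at most $2^d$ powers of $f$, separated by uniformly bi-Lipschitz maps. Its expansion lies in $[C^{-1}\lambda^{ak},C\lambda^{bk}]$, with $C$ independent of $k$.

Compose $\Delta_\lambda$ with these maps for $k=1,2,4,\dots,2^{j-1}$. The result is a model of ratio $\lambda^{2^j}$ which induces a homothety of $V$. Its exponents along the fibres are within $O(j2^{-j})$ of $(a,b)$. For $j$ large, Lemma 2 shows that a high power of it has the required exponents. q.e.d.

### 9.2 Proof of Theorem 3

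For $\mathbb HH^m$, the Lie algebra of $N$ is $\mathbb H^{m-1}\oplus\operatorname{Im}\mathbb H$, with bracket $[x,y]=\operatorname{Im}\sum\bar x_jy_j$. Since $3(\ell-1)\le m-1$, it contains the ideal
$$\mathbb R[\mathbf i]^{\ell-1}\oplus\mathbb R[\mathbf j]^{\ell-1}\oplus\mathbb R[\mathbf k]^{\ell-1}\oplus\operatorname{Im}\mathbb H .$$
This is a product of three Heisenberg algebras of dimension $2\ell-1$, with $\ell\ge3$. The product of three copies of the model of Theorem 2 has exponents close to $(1,1+\frac1\ell)$. Lemma 16 and Proposition 15 give the upper bound. The lower bound is that of [P3], with $n=4m-1$ and $Q=4m+2$. q.e.d.

## References

[AG] V. I. Arnold, A. B. Givental, *Symplectic geometry*, in Dynamical Systems IV, Springer, 1990.

[CS] A. Calder, J. Siegel, *On the width of homotopies*, Topology 19 (1980).

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-principle*, Amer. Math. Soc., 2002.

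[G1] M. Gromov, *Partial differential relations*, Springer, 1986.

[G2] M. Gromov, *Asymptotic invariants of infinite groups*, Cambridge Univ. Press, 1993.

[G3] M. Gromov, *Carnot–Carathéodory spaces seen from within*, in Sub-Riemannian Geometry, Birkhäuser, 1996.

[GK] M. Guysinsky, A. Katok, *Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations*, Math. Res. Lett. 5 (1998).

[H] L. Hernández, *Kähler manifolds and 1/4-pinching*, Duke Math. J. 62 (1991).

[N] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).

[P1] P. Pansu, *Cohomologie $L^p$ et pincement*, Comment. Math. Helv. 83 (2008); arXiv:1207.5617.

[P2] P. Pansu, *Pincement du plan hyperbolique complexe*, arXiv:1103.4460.

[P3] P. Pansu, *On the quasisymmetric Hölder-equivalence problem for Carnot groups*, Ann. Fac. Sci. Toulouse Math. 29 (2020), 951–969.

[P4] P. Pansu, *Cup-products in $L^{q,p}$-cohomology: discretization and quasi-isometry invariance*, arXiv:1702.04984.

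[WY] S. Wenger, R. Young, *Constructing Hölder maps to Carnot groups*, arXiv:1810.02700.

[YZ] S.-T. Yau, F. Zheng, *Negatively 1/4-pinched Riemannian metric on a compact Kähler manifold*, Invent. Math. 103 (1991).

**Keywords:** curvature pinching, symmetric space, Heisenberg group, expanding map, contact structure, $L^p$-cohomology.

**Mathematics Subject Classification:** 53C20, 53C35, 37D20, 53D10.
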